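# Support Recovery with Arbitrary Priors: An Exact Reduction to Gaussian Denoising

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sharp limits on recovering the support of a signal are known mainly when the support is uniformly random or the entries are independent. In this paper, we study Gaussian measurement matrices with an arbitrary prior in arbitrary dimension, and a general channel acting on one or several linear projections. We show that support recovery reduces to denoising: the measurements are worth one observation of the signal in Gaussian noise, at a signal-to-noise ratio given by a variational formula. For partial recovery, we obtain matching achievability and converse bounds on the error probability. For exact recovery over an arbitrary family of supports, we obtain the sharp threshold under a smoothness condition on the channel. These results rest on a dimension-free formula for the information density, which holds for every prior and every multi-index channel of finite mutual information, and on an explicit coupling of the two problems. We apply them to structured sublinear sparsity, hidden cliques, and stationary ergodic signals.

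## I. Introduction

In support recovery, one observes noisy functions of an unknown signal and must locate its non-zero entries. Scarlett and Cevher [1] gave a common framework for linear and non-linear versions of this problem with a uniformly random support. They obtained sharp thresholds in several sparse regimes, and proposed structured sparsity as a further direction.

Here we let the signal have an arbitrary distribution. The signal is a matrix $\beta\in\mathbb R^{p\times r}$ with $r$ fixed, so that $r=1$ is the usual vector case. Its support $S$ is its set of non-zero rows. Each observation is generated according to
$$(Y\,|\,X=x,\beta=b)\sim W(\,\cdot\,|\,b^Tx),\tag{1}$$
where $X\in\mathbb R^p$ is standard Gaussian and $W$ is a known channel. We seek the number $n$ of measurements needed to recover $S$ exactly or partially, including the constant factor, with no limit on computation. The setting includes the following examples.

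*Linear and quantized models.* With $r=1$ and $Z\sim N(0,\sigma^2)$, one may take $Y=\langle X,\beta\rangle+Z$ or $Y=\mathrm{sign}(\langle X,\beta\rangle+Z)$. Logistic, Poisson, and gamma regression also have the form (1).

*Multi-index models.* With $r>1$, we obtain jointly sparse vectors, multi-class classification, and neural networks with $r$ hidden units.

*Structured supports.* The support may be a subtree, a union of blocks, a clique, or a realization of a Markov chain. Such structure can reduce $n$ to the order of $|S|$ [2], or even below it.

### A. Previous Work and Contributions

For uniformly random supports, scaling laws and bounds on the constants were given in [1], [3], [4], among others. For i.i.d. priors, the replica method predicts the mutual information, along with a decoupling into Gaussian channels [5], [6]. The predicted mutual information and mean square error were established for the linear model in [7], [8], for generalized linear models in [9], and in certain sublinear regimes in [10], [11].

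There are rigorous extensions to multi-index models with i.i.d. rows [12], under a technical assumption that its authors note later methods can avoid, and to signals generated by networks with random weights [13], [14]. For more general priors, related formulas have been derived heuristically [15], [16]. Message passing with non-separable denoisers [17] gives achievability results, but no converse. The known proofs of the formulas use independence to obtain concentration, which fails for a general prior.

**High-level Contributions:**

1. We reduce *partial support recovery* to denoising, with matching bounds on the error probability (Theorem 4). The proof gives a decoupling principle for priors with no product structure (Theorem 3).
2. We give the threshold for *exact recovery* of a signal drawn uniformly from an arbitrary finite set, in terms of the denoising problem (Theorem 5).
3. We find the limiting distribution of the information density and of the optimal squared error for every prior (Theorems 1 and 2). No relation between $n$ and $p$ is assumed, and $W$ need not be smooth.

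**Contributions for Specific Models:** Table I summarizes the applications. Its quantities are defined in Sections II–IV.

| Support | Result | Criterion | Sharp limit |
|---|---|---|---|
| Structured, with $k=o(n)$ | Cor. 1 | Partial | Missed fraction $\arg\min_e\{\rho(e)+tJ(e)\}$ |
| Clique on $q=v^\theta$ of $v$ vertices | Cor. 2 | Exact | $n=\max\big\{\frac1{J(1)},\frac{1+\sqrt\theta}{(1-\sqrt\theta)F_0}\big\}\,q\log\frac vq$ |
| Stationary ergodic, with $k=\Theta(p)$ | Cor. 3 | Partial | Missed fraction $\alpha(\gamma^*)$ |

*Table I: Overview of the applications.*

Several of our tools come from earlier work. Tracking the information one measurement at a time follows [7], and the Hamilton–Jacobi viewpoint is due to Mourrat [18]; see also [14], [19], [20]. Our conditioning step is in the spirit of the treatment of mixed channels in [21], and a related restriction to slices appears for spin glasses in [22]. We also use perturbation by weak side information [23], the update statistic of generalized approximate message passing [24], and Lindeberg replacement [25].

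### B. Structure of the Paper

Section II describes the model. Section III states the general results, Section IV applies them, and Section V proves them. Section VI lists what remains open.

### C. Notation

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Frobenius inner product and norm, and $\mathbf I$ for the identity. The cone of positive semidefinite $r\times r$ matrices is $\mathbb S_+$, and $\mathcal B:=\{E:0\preceq E\preceq\mathbf I\}$. Monotonicity for matrices refers to $\preceq$. When $r=1$, we write $e,\gamma$ in place of $E,\Gamma$.

The information density of an observation $O$ is $\imath(\beta;O):=\log\frac{dP_{O|\beta}}{dP_O}(O)$. We set $\mathrm{mmse}(\theta|O):=\mathbb E\|\theta-\mathbb E[\theta|O]\|^2$ and $\mathrm{mmse}(O):=\mathrm{mmse}(\beta|O)$. Each occurrence of $\mathbf Z$ in the definition of an observation is a fresh standard Gaussian array. The constant $C$ does not depend on $N$ or $p$, and $o_P$ refers to convergence in probability. Logarithms are natural.

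## II. Problem Setup

### A. Model and Assumptions

All quantities are indexed by a scale $N\to\infty$, such as $p$ or $k\log\frac pk$. For $t\ge0$, let $\mathbf D_t$ consist of the first $n=\lfloor tN\rfloor$ pairs $(X_i,Y_i)$. We assume the following.

- **[A1]** The dimension $p$ and the prior are arbitrary, subject to $\|\beta^T\beta-\mathbf I\|\le\epsilon_N$ almost surely for some $\epsilon_N\to0$.
- **[A2]** Given $\beta$, the pairs $(X_i,Y_i)$ are i.i.d., with $X_i\sim N(0,\mathbf I)$ and $Y_i$ as in (1). Neither $r$ nor $W$ depends on $N$. The decoder knows $W$ and the prior.
- **[A3]** For some $a>1$, we have $I(U;Y)<\infty$ when $U\sim N(0,a\mathbf I)$ and $Y\sim W(\cdot|U)$.
- **[A4]** When $U\sim N(0,\mathbf I)$, the vector $\mathbb E[U|Y]$ has non-singular covariance.

If $\beta^T\beta\to\mathbf I$ only in probability, then [A1] holds after conditioning on an event of probability $1-o(1)$. This changes error probabilities by $o(1)$ and information densities by $o_P(1)$. Assumption [A4] excludes ambiguities such as an unidentifiable sign, and is not needed for Theorem 1.

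Given a nominal sparsity $k$, support decoders output sets $\hat S$ of size $k$. For an observation $O$, we let $P_{\rm e}(O,\alpha)$ be the smallest achievable value of $\mathbb P[|S\setminus\hat S|>\alpha k]$, and $P_{\rm e}(O)$ the smallest achievable value of $\mathbb P[\hat\beta\ne\beta]$.

A *hint* for $O$ is any random variable $A$, jointly distributed with $(\beta,O)$, such that $I(\beta;A|O)=o(N)$.

### B. Information-Theoretic Definitions

*1) The channel.* For $E\in\mathcal B$, let $U_0\sim N(0,\mathbf I-E)$ and $U_1\sim N(0,E)$ be independent, let $Y\sim W(\cdot|U_0+U_1)$, and define
$$J(E):=I(U_1;Y|U_0).\tag{2}$$
For $r=1$, this is the quantity $I_{s_{\rm dif},s_{\rm eq}}$ of [1], with $e$ equal to the signal energy on $s_{\rm dif}$. For $E\succ0$, we also define
$$g(U_0,Y):=E^{-1}\mathbb E[U_1|U_0,Y],\qquad F(E):=\mathbb E[gg^T].\tag{3}$$
In the linear model, $J(e)=\frac12\log(1+e/\sigma^2)$ and $F(e)=1/(\sigma^2+e)$.

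*2) The prior.* For $\Gamma\in\mathbb S_+$, the *denoising problem* has the observation
$$\mathbf V_\Gamma:=\beta(N\Gamma)^{1/2}+\mathbf Z.\tag{4}$$
The *profile* of a realization $b$ is the function
$$\phi_b(\Gamma):=\tfrac1N D\big(P_{\mathbf V_\Gamma|\beta=b}\,\big\|\,P_{\mathbf V_\Gamma}\big).\tag{5}$$
Profiles vanish at zero and are uniformly Lipschitz (Lemma 2), so they lie in a compact space under locally uniform convergence. After passing to a subsequence, we may therefore assume that $\phi_\beta$ converges in distribution to a random function $\phi$. We do so throughout.

We call the prior *stable* if $\phi$ is deterministic. In that case, $\phi(\Gamma)=\lim\frac1NI(\beta;\mathbf V_\Gamma)$.

*3) The variational problem.* We define
$$R(E):=\sup_{\Gamma\in\mathbb S_+}\big\{\phi(\Gamma)-\tfrac12\langle\Gamma,E\rangle\big\},\tag{6}$$
$$\Phi(t,\Gamma):=\min_{E\in\mathcal B}\big\{R(E)+tJ(E)+\tfrac12\langle\Gamma,E\rangle\big\}.\tag{7}$$
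The function $R$ is convex and lower semicontinuous, and may take the value $+\infty$.

We call $t>0$ *regular* if the minimizer in $\Phi(t,0)$ is almost surely unique, and we denote it by $E^*=E^*(t)$. When $E^*\succ0$, the *effective signal-to-noise ratio* is
$$\Gamma^*:=tF(E^*).\tag{8}$$

## III. General Achievability and Converse Bounds

### A. Information Density and Squared Error

**Theorem 1.** *Assume [A1]–[A3]. Then $\Phi(0,\cdot)=\phi$ almost surely, and for all $t\ge0$ and $\Gamma\in\mathbb S_+$,*
$$\tfrac1N\,\imath(\beta;\mathbf D_t,\mathbf V_\Gamma)\to\Phi(t,\Gamma)\tag{9}$$
*in distribution, jointly with $\phi_\beta\to\phi$ and over any finite set of points $(t,\Gamma)$. The expectations also converge.*

*Proof.* See Section V-B. ∎

In particular, $\frac1NI(\beta;\mathbf D_t)\to\mathbb E\min_E\{R(E)+tJ(E)\}$. For i.i.d. priors this is the replica formula. In general, the minimum must be taken separately for each realization of $\phi$.

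**Theorem 2.** *Assume [A1]–[A4]. All but countably many $t$ are regular. For regular $t$, the posterior mean $m=\mathbb E[\beta|\mathbf D_t]$ satisfies $(\beta-m)^T(\beta-m)\to E^*(t)$ in distribution. Conversely, every estimator based on $\mathbf D_t$ and a hint satisfies*
$$\|\beta-\hat\beta\|^2\ge\|\beta-m\|^2-o_P(1).\tag{10}$$

*Proof.* See Section V-C. ∎

### B. Partial Recovery

The next result shows that the measurements lack only $o(N)$ nats of what is needed to generate the denoising observation.

**Theorem 3.** *Assume [A1]–[A4]. Let the prior be stable, and let $t$ be regular with $E^*\succ0$. Then $\mathbf D_t$ and $\mathbf V_{\Gamma^*}$ can be coupled, with the same $\beta$, so that*
$$I(\beta;\mathbf V_{\Gamma^*}|\mathbf D_t)=o(N),\qquad\mathbb E\big\|\mathbb E[\beta|\mathbf D_t]-\mathbb E[\beta|\mathbf V_{\Gamma^*}]\big\|^2\to0.\tag{11}$$

*Proof.* See Section V-D. ∎

For support recovery, we require that few non-zero rows be negligibly small.

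- **[A5]** We have $k=O(N)$, $|S|/k\to1$ uniformly, and $\lim_{a\to0}\limsup_N\frac1k\mathbb E\,\#\{j\in S:\|\beta_j\|\le a/\sqrt k\}=0$.

**Theorem 4.** *Under [A5] and the conditions of Theorem 3, we have for all $\alpha\ge0$ and $\eta>0$ that*
$$P_{\rm e}(\mathbf D_{t+\eta},\alpha+\eta)\le P_{\rm e}(\mathbf V_{\Gamma^*},\alpha)+o(1).\tag{12}$$
*Conversely,*
$$P_{\rm e}(\mathbf D_t,\alpha)\ge P_{\rm e}(\mathbf V_{\Gamma^*+\eta\mathbf I},\alpha+\eta)-o(1).\tag{13}$$

*Proof.* See Section V-E. ∎

No hint appears in (12)–(13). Since the error probabilities themselves are compared, a strong converse for denoising yields one for (1).

If instead $E^*=0$, then Theorem 2 and [A5] show that the $k$ largest rows of $m$ miss only $o_P(k)$ elements of $S$. For $r=1$, these two cases are exhaustive.

### C. Exact Recovery

Here we take $r=1$ and impose a smoothness condition. It holds for the linear, noisy 1-bit, and logistic models.

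- **[A6]** The channel has a positive density $w(y|u)$ that is continuously differentiable in $u$. Let $g_0(u,y):=\partial_u\log w(y|u)$, $U\sim N(0,1)$, and $Y\sim W(\cdot|U)$. There is a sub-Gaussian random variable $B=B(U,Y)$ such that $|g_0(U+x,Y)|\le B+C|x|$ for all $x$.

Let $F_0:=\mathbb E[g_0(U,Y)^2]$ be the Fisher information, and define
$$t_0:=\sup_{e\in(0,1]}\frac{R(0)-R(e)}{J(e)},\qquad\gamma_0:=\inf\{\gamma:P_{\rm e}(\mathbf V_\gamma)\to0\},\tag{14}$$
with $t_0=\infty$ if $R(0)=\infty$.

**Theorem 5.** *Assume [A2]–[A4] and [A6]. Let $\beta$ be uniform on an arbitrary finite set $\mathcal T$ of unit vectors, and let this prior be stable. Set*
$$t^*:=\max\{t_0,\ \gamma_0/F_0\}.\tag{15}$$
*Then $P_{\rm e}(\mathbf D_t)\to0$ if $t>t^*$, and $P_{\rm e}(\mathbf D_t)\not\to0$ if $t<t^*$. In the latter case, $P_{\rm e}(\mathbf D_t)\to1$ if either $t<t_0$, or $P_{\rm e}(\mathbf V_\gamma)\to1$ for all $\gamma<\gamma_0$.*

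*Proof.* See Section V-F. ∎

Taking $\beta=\mathbf 1_S/\sqrt k$ gives the threshold for exact support recovery over an arbitrary family of supports.

## IV. Applications to Specific Models

Each application has the same steps: compute $\phi$, solve (7), and analyze the denoising problem. We take $r=1$ and any channel satisfying [A3]–[A4]. By Lemma 1 below, $J$ is then concave.

### A. Structured Supports with Sublinear Sparsity

For a fixed set $s$, let $c(s):=-\log\mathbb P[s\subseteq S]$. The following formula resembles the expectation thresholds that arise for planted subgraphs [26].

**Proposition 1.** *If $|S|=k=o(N)$, then for any prior satisfying [A1] and any $\gamma>0$,*
$$\tfrac1N\imath(\beta;\mathbf V_\gamma)=\min_{s\subseteq S}\Big\{\frac{c(s)}N+\frac\gamma2\|\beta_{S\setminus s}\|^2\Big\}+o_P(1).\tag{16}$$

*Proof.* See Appendix B. ∎

**Corollary 1.** *Let $\beta=\mathbf 1_S/\sqrt k$ with $|S|=k=o(N)$. Suppose that $\frac1N\min\{c(s):s\subseteq S,\ |s|\ge(1-e)k\}$ converges in probability, uniformly in $e\in[0,1]$, to a continuous deterministic function $\rho(e)$. For regular $t$, the value $e^*(t)$ minimizes $\rho+tJ$. We have $P_{\rm e}(\mathbf D_t,\alpha)\to0$ if $\alpha>e^*(t)$, and $P_{\rm e}(\mathbf D_t,\alpha)\to1$ if $\alpha<e^*(t)$. Moreover,*
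$$t_0=\sup_{e\in(0,1]}\frac{\rho(0)-\rho(e)}{J(e)}.\tag{17}$$

*Proof.* By Proposition 1, the prior is stable and $R$ is the convex envelope of $\rho$. Since $a-tJ$ is convex for every constant $a$, it lies below $\rho$ if and only if it lies below $R$. This gives the formulas for $e^*$ and $t_0$.

For any decoder, $S\cap\hat S$ is a hint of at most $k$ bits. The estimate $\mathbf 1_{S\cap\hat S}/\sqrt k$ has squared error $|S\setminus\hat S|/k$, so the converse follows from Theorem 2.

For achievability, choose a regular $t'<t$ with $e^*(t')<\alpha$, and let $m=\mathbb E[\beta|\mathbf D_{t'}]$. For small $a>0$, the list $\{j:m_j>a/\sqrt k\}$ has at most $k/a^2$ elements, and omits at most $k\|\beta-m\|^2/(1-a)^2$ elements of $S$. Its intersection with $S$ is a hint. Lemmas 4 and 6 replace this hint by the remaining measurements. ∎

When $S$ is uniform on a family, $c(S)-c(s)$ is the logarithm of the number of members containing $s$. Thus (17) is the ratio found in [1], with this number in place of the binomial coefficient.

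### B. Hidden Cliques

Let $S$ be the edge set of a uniformly random clique on $q=\lfloor v^\theta\rfloor$ out of $v$ vertices, where $\theta\in(0,1)$. Thus $p=\binom v2$ and $k=\binom q2$. Let $\beta=\mathbf 1_S/\sqrt k$ and $N=q\log\frac vq$, which is much smaller than $k$.

**Corollary 2.** *Under [A6], the exact recovery threshold in Theorem 5 is*
$$t^*=\max\Big\{\frac1{J(1)},\ \frac{1+\sqrt\theta}{(1-\sqrt\theta)F_0}\Big\}.\tag{18}$$

*Proof.* In $\mathbf V_\gamma$, the clique edges have mean $\mu$, where $q\mu^2=(2\gamma+o(1))\log\frac vq$. Hajek, Wu and Xu [27] show that all but $o(q)$ vertices can be recovered if $\liminf q\mu^2/\log\frac vq>4$. They also show that the sharp threshold for exact recovery is
$$q\mu^2=\max\big\{4\log\tfrac vq,\ 2(\sqrt{\log v}+\sqrt{\log q})^2\big\}.$$
Hence $\gamma_0=\max\{2,\frac{1+\sqrt\theta}{1-\sqrt\theta}\}$, and Fano's inequality for approximate recovery gives $\mathbb E\phi(\gamma)\ge1$ for $\gamma>2$.

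We also have $\phi\le1$ by counting, and $\phi$ has slope at most $\frac12$ by Theorem 1. These facts force $\phi(\gamma)=\min\{\gamma/2,1\}$. Thus $R(e)=1-e$ and $t_0=1/J(1)$. Finally, $1/J(1)\ge2/F_0$ by (35) below. ∎

### C. Stationary Ergodic Signals

Let $(\xi_j)_{j\in\mathbb Z}$ be stationary and ergodic, with $\mathbb E\xi_0^2=1$ and $\kappa:=\mathbb P[\xi_0\ne0]$. Markov and hidden Markov supports are examples. Let $\beta=(\xi_1,\dots,\xi_p)/\sqrt p$, $N=p$, and $k=\lfloor\kappa p\rfloor$.

Let $\phi(\gamma)$ be the mutual information rate between $(\xi_j)$ and $(\sqrt\gamma\xi_j+Z_j)$. Let $\pi_j$ be the probability that $\xi_j\ne0$ given the entire latter sequence, and define
$$\alpha(\gamma):=1-\min_{\lambda\in[0,1]}\big\{\lambda+\kappa^{-1}\mathbb E[(\pi_0-\lambda)^+]\big\}.\tag{19}$$

**Corollary 3.** *For all but countably many $t$ with $e^*(t)>0$, we have $P_{\rm e}(\mathbf D_t,\alpha)\to0$ if $\alpha>\alpha(\gamma^*)$, and $P_{\rm e}(\mathbf D_t,\alpha)\to1$ if $\alpha<\alpha(\gamma^*)$.*

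*Proof.* The ergodic theorem gives [A1] and [A5] after conditioning on a likely event. The ergodic theorem for densities [28] states that the normalized negative log-density of the noisy sequence converges to its entropy rate. The prior is therefore stable, with the stated profile.

In the denoising problem, rank the indices by their posterior probabilities given a long window, breaking ties at random. By the ergodic theorem and martingale convergence, this misses a fraction $\alpha(\gamma)+o_P(1)$. No decoder is asymptotically better on average, since
$$\mathbb E|S\cap\hat S|=\mathbb E\sum_{j\in\hat S}\pi_j\le\lambda k+p\,\mathbb E[(\pi_0-\lambda)^+].$$

Suppose that some decoder were better by $\epsilon$ with probability $\epsilon$. A one-bit hint selects the better of the two decoders, so Lemma 6 would give $\alpha(\gamma')\le\alpha(\gamma)-\epsilon^2$ for all $\gamma'>\gamma$. Hence denoising has a strong converse at each continuity point of the monotone function $\alpha(\cdot)$.

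Since $\gamma^*(t)$ is strictly increasing, it is such a point for all but countably many $t$. Now apply (13) at $t$, and apply (12) at regular $t'\uparrow t$, for which $\gamma^*(t')\to\gamma^*(t)$. ∎

## V. Proofs of General Bounds

### A. Preliminary Results

We use two known facts about a random matrix $\theta$ with side information $O$.

**(F1)** [29], [30]. If $\theta$ has finite fourth moments, then $\Lambda\mapsto I(\theta;\theta\Lambda^{1/2}+\mathbf Z|O)$ is concave and continuously differentiable on $\mathbb S_+$. Its gradient is $\frac12\mathbb E[(\theta-m)^T(\theta-m)]$, where $m$ is the posterior mean given both observations. Independent observations with matrices $\Lambda$ and $\Lambda'$ are together equivalent to one with $\Lambda+\Lambda'$.

**(F2)** [31]. Let $\theta$ be bounded, let $(B_u)$ be an independent Brownian motion, and let $m_u=\mathbb E[\theta|O,u\theta+B_u]$. The information density of $\tau\theta+B_\tau$ given $O$ equals
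$$\frac12\int_0^\tau\|\theta-m_u\|^2du+\int_0^\tau\langle\theta-m_u,dB_u\rangle.$$

Now let $\theta$ be a bounded function of $\beta$, and let $V=\sqrt\tau\theta+\mathbf Z$. For any $A$, we have $I(\beta;V|O)\le I(\beta;V|O,A)+I(\beta;A|O)$, so (F1) gives
$$\mathrm{mmse}(\theta|O,V)\le\mathrm{mmse}(\theta|O,A)+\tfrac2\tau I(\beta;A|O).\tag{20}$$
Moreover, if $a$ is a function of $O$ with $\|a\|=1$, then comparison with the estimator $V/\sqrt\tau$ gives
$$\mathbb E\big\langle a,\theta-\mathbb E[\theta|O,V]\big\rangle^2\le1/\tau.\tag{21}$$

**Lemma 1.** *Under [A3], the following hold.*

*(i) $J$ is continuous and non-decreasing on $\mathcal B$. It is a uniform limit of smooth functions $J_\epsilon$ whose gradients are positive semidefinite and non-increasing.*

*(ii) For $E\succ0$, $J$ has the continuous, non-increasing gradient $\frac12F(E)$.*

*(iii) The information density of one measurement is uniformly integrable over all priors $\mu$ satisfying [A1], for large $N$. Suppose that $\mu$ has mean $m$, that its covariance on $\mathbb R^{pr}$ vanishes in operator norm, and that $\int(b-m)^T(b-m)\,d\mu\to E$. Then the mutual information of one measurement tends to $J(E)$.*

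*Proof.* See Appendix A. ∎

Under [A4], we have $F(E)\succeq F(\mathbf I)\succ0$, so $J$ is strictly increasing.

For $r>1$, $J$ need not be concave. We use two substitutes for concavity. First, any function $K$ with a continuous non-increasing gradient satisfies
$$K(E')\le K(E)+\langle\nabla K(E),E'-E\rangle\qquad\text{whenever }E'\succeq E.\tag{22}$$
Second, if $\lambda$ is random and $\lambda\mapsto E_\lambda\in\mathcal B$ is monotone with mean $\bar E$, then (cf. Brunk [32])
$$\mathbb E J(E_\lambda)\le J(\bar E).\tag{23}$$
To see this, set $G_\lambda=\nabla J_\epsilon(\bar E+a(E_\lambda-\bar E))$ for $a\in[0,1]$, and let $\lambda'$ be an independent copy of $\lambda$. The derivative of $\mathbb EJ_\epsilon(\bar E+a(E_\lambda-\bar E))$ in $a$ is $\frac12\mathbb E\langle G_\lambda-G_{\lambda'},E_\lambda-E_{\lambda'}\rangle\le0$. Integrate over $a$ and let $\epsilon\to0$.

For $z=(t,\Gamma)$, write $i_N(z)$ for the left-hand side of (9). Extend (5) by setting $\phi_b(z):=\mathbb E[i_N(z)|\beta=b]$.

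**Lemma 2.** *The sequence $i_N(z)$ is uniformly integrable, and $\mathbb E|i_N(z)-\phi_\beta(z)|\to0$. Moreover, $\mathbb E|\phi_\beta(z)-\phi_\beta(z')|\le C\|z-z'\|+C/N$, and the profiles (5) are $C$-Lipschitz.*

*Proof.* See Appendix A. ∎

We call $O=(\mathbf D_t,\mathbf V_\Gamma)$ *robust* if
$$\lim_{\delta\to0}\limsup_N\big[\mathrm{mmse}(O)-\mathrm{mmse}(\mathbf D_t,\mathbf V_{\Gamma+\delta\mathbf I})\big]=0.$$

**Lemma 3.** *Let $O$ be robust, and let $m=\mathbb E[\beta|O]$. Then:*

*(a) $\mathbb E\|\mathbb E[\beta|O,A]-m\|^2\to0$ for every hint $A$.*

*(b) $\mathbb E\|\mathrm{Cov}(\beta|O)\|_{\rm op}\to0$.*

*(c) For each $H\in\mathcal B$,*
$$\lim_{\delta\to0}\limsup_N\mathbb E\Big|\big\langle H,(\beta-m)^T(\beta-m)\big\rangle-\tfrac2\delta\big(\phi_\beta(t,\Gamma+\delta H)-\phi_\beta(t,\Gamma)\big)\Big|=0.$$

*Proof.* The quantity in (a) equals $\mathrm{mmse}(O)-\mathrm{mmse}(O,A)$, which vanishes by (20) with $\tau=\delta N$. For (b), apply (21) with $\tau=\sqrt N$ and with $a$ a leading eigenvector of the covariance. Then apply (a) to the hint $V$.

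For (c), apply (F2) with $\theta=\beta H^{1/2}$ and $\tau=\delta N$. The stochastic integral is $O(\sqrt N)$ in $L^2$. Throughout the time interval, the posterior mean of $\beta$ differs from $m$, in mean square, by at most the difference appearing in the definition of robustness. Finally, Lemma 2 replaces $i_N$ by $\phi_\beta$. ∎

**Lemma 4.** *Under [A4], there are $r\times r$ matrices $K_\beta\to\mathbf I$, uniformly in $\beta$, with the following property. From $\ell$ measurements, one can generate an observation whose law given $\beta$ is within total variation distance $C\sqrt{\tau/\ell}$ of that of $\sqrt\tau\beta K_\beta+\mathbf Z$.*

*Proof.* Truncating $\mathbb E[U|Y]$ and normalizing gives a bounded $h$ with $\mathbb E[Uh(Y)^T]=\mathbf I$. Then $\mathbb E[Xh(Y)^T|\beta]=\beta K_\beta$ with $K_\beta\to\mathbf I$. We may assume that $\tau/\ell$ is small. With $h_i=h(Y_i)$, output
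$$\frac{\sqrt\tau}\ell\sum_iX_ih_i^T+\mathbf Z\Big(\mathbf I-\frac\tau{\ell^2}\sum_ih_ih_i^T\Big)^{1/2}.$$
Let $\Pi$ project onto the column span of $\beta$, and condition on $\beta$ and all $(\Pi X_i,Y_i)$. The component of the output orthogonal to this span is exactly standard Gaussian. The other component is an independent Gaussian in dimension $r^2$, with covariance $\mathbf I-O(\tau/\ell)$. Its mean is at expected squared distance $O(\tau/\ell)$ from $\sqrt\tau\beta K_\beta$. Pinsker's inequality completes the proof. ∎

### B. Proof of Theorem 1

In the first four steps, we suppose that $\phi_\beta(z)\to\Psi(z)$ in $L^1$ for every $z$, with $\Psi$ deterministic. We show that $\Psi=\Phi$, where $\Phi$ is formed from $\phi=\Psi(0,\cdot)$.

*1) Slopes.* The function $\Psi$ is Lipschitz. By (F1), it is concave in $\Gamma$. For $H\succeq0$, the increment $\Psi(t,\Gamma+H)-\Psi(t,\Gamma)$ lies in $[0,\frac12\mathrm{tr}H]$ and is non-increasing in $(t,\Gamma)$. Define $R_t$ by (6) with $\Psi(t,\cdot)$ in place of $\phi$. Then
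$$\Psi(t,\Gamma)=\min_{E\in\mathcal B}\big\{R_t(E)+\tfrac12\langle\Gamma,E\rangle\big\}.\tag{24}$$
We call the minimizers the *slopes* at $(t,\Gamma)$. They are the $E\in\mathcal B$ for which $E/2$ is a supergradient in $\Gamma$. For $\Gamma\succ0$, every supergradient has this form. Limits of slopes are slopes, which also gives their existence at singular $\Gamma$.

Let $K$ be differentiable at $E$, with $\nabla K(E)\succeq0$. By the convexity of $R_t$,
$$E\text{ minimizes }R_t+K\text{ on }\mathcal B\ \Longrightarrow\ E\text{ is a slope at }(t,2\nabla K(E)).\tag{25}$$
Next, if $E$ and $E'$ are slopes at $(t,\Gamma)$ and $(t',\Gamma')$, then
$$t\le t',\ \Gamma\prec\Gamma'\ \Longrightarrow\ E'\preceq E.\tag{26}$$
Indeed, for all small $H\succeq0$,
$$\tfrac12\langle E',H\rangle\le\Psi(t',\Gamma')-\Psi(t',\Gamma'-H)\le\Psi(t,\Gamma+H)-\Psi(t,\Gamma)\le\tfrac12\langle E,H\rangle.$$

By (26), the slopes along a line $\Gamma+\lambda\mathbf I$ are monotone, and hence unique for all but countably many $\lambda$. For $\Gamma\succ0$, let $\mathsf E(t,\Gamma)$ be the limit of the slopes at $(t,\Gamma-\lambda\mathbf I)$ as $\lambda\downarrow0$. It is a slope at $(t,\Gamma)$, and it dominates every slope at $(t',\Gamma)$ with $t'\ge t$.

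*2) The value of one measurement.* Suppose that $\Gamma\succ0$ and that the slope $E$ at $(t,\Gamma)$ is unique. By (F1) and concavity, the limit points of the expected error matrix at an interior point are slopes there. Since slopes at nearby points approach $E$, the observation $(\mathbf D_t,\mathbf V_\Gamma)$ is robust. Lemma 3 gives
$$(\beta-m)^T(\beta-m)\to E,\qquad m^T(\beta-m)\to0\qquad\text{in }L^1.\tag{27}$$
By this and Lemma 3(b), the posterior satisfies the conditions of Lemma 1(iii) in probability. The conditional mutual information of the next measurement therefore tends to $J(E)$.

The information in conditionally i.i.d. measurements is concave in their number, so $J(E)$ is a supergradient of $\Psi(\cdot,\Gamma)$ at $t$. By continuity, so is $J(\mathsf E(t,\Gamma))$, for every $t$ and every $\Gamma\succ0$. Integrating this monotone supergradient gives
$$\Psi(t,\Gamma)-\Psi(u,\Gamma)=(t-u)\big(J(\mathsf E(u,\Gamma))+o(1)\big)\qquad\text{as }u\uparrow t.\tag{28}$$

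*3) Upper bound.* Fix $T,\delta>0$ and $E_0\in\mathcal B$ with $R(E_0)<\infty$. Let
$$a:=\delta+\max\{J(E):E\in\mathcal B,\ E\preceq E_0+\delta\mathbf I\},$$
so that $a\to J(E_0)$ as $\delta\to0$. With $\lambda$ uniform on $(0,\delta)$, consider
$$\Theta(t,\Gamma):=\mathbb E\Psi(t,\Gamma+\lambda\mathbf I)-\tfrac12\langle\Gamma,E_0+\delta\mathbf I\rangle-ta.$$
Since $\Theta\le R(E_0)+r\delta+Ct-\frac\delta2\mathrm{tr}\,\Gamma$, it has a maximizer $(t,\Gamma)$ on $[0,T]\times\mathbb S_+$.

For almost every $\lambda$, the slope $E_\lambda$ at $(t,\Gamma+\lambda\mathbf I)$ is unique. Differentiating $\Theta$ in positive semidefinite directions gives $\bar E:=\mathbb EE_\lambda\preceq E_0+\delta\mathbf I$.

Suppose that $t>0$. Then $\mathsf E(u,\Gamma+\lambda\mathbf I)\to E_\lambda$ as $u\uparrow t$. By (28) and (23), the left derivative of $\Theta$ in $t$ is
$$\mathbb EJ(E_\lambda)-a\le J(\bar E)-a<0,$$
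which contradicts maximality. Thus $t=0$, and $\Theta\le R(E_0)+r\delta$ everywhere. Letting $\delta\to0$ and optimizing $E_0$ gives $\Psi\le\Phi$.

*4) Lower bound.* Fix $T>0$ and $\Gamma_0\succ0$, and define the Lipschitz function
$$\psi(t):=\min_{E\in\mathcal B}\big\{R_t(E)+(T-t)J_\epsilon(E)+\tfrac12\langle\Gamma_0,E\rangle\big\}.$$
Let $E$ be a minimizer at $t\in(0,T)$. By (25), it is a slope at $(t,\Gamma)$, where $\Gamma=\Gamma_0+2(T-t)\nabla J_\epsilon(E)\succ0$.

For $u<t$, use $E_u:=\mathsf E(u,\Gamma)\succeq E$ as a candidate in $\psi(u)$. By (24) and (22),
$$\begin{aligned}\psi(u)&\le\Psi(u,\Gamma)+(T-t)\big[J_\epsilon(E_u)-\langle\nabla J_\epsilon(E),E_u\rangle\big]+(t-u)J_\epsilon(E_u)\\&\le\Psi(u,\Gamma)+\psi(t)-\Psi(t,\Gamma)+(t-u)J_\epsilon(E_u).\end{aligned}$$
By (28), we obtain $\psi'\ge-\|J-J_\epsilon\|_\infty$ almost everywhere. Hence
$$\Psi(T,\Gamma_0)=\psi(T)\ge\Phi(T,\Gamma_0)-2T\|J-J_\epsilon\|_\infty.$$
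Let $\epsilon\to0$, and extend to singular $\Gamma_0$ by continuity.

*5) General priors.* Let $(z_j)$ be a dense sequence containing the points of interest. The random element $(\phi_\beta(0,\cdot),\phi_\beta(z_1),\phi_\beta(z_2),\dots)$ is tight. Take any subsequential limit law, and any point $(\varphi,x_1,x_2,\dots)$ in its support. By shrinking neighborhoods of this point slowly, we find sets $\mathcal A_N$ of prior probability at least $1/N$ on which the element converges uniformly to the point.

Let primes refer to the prior conditioned on $\mathcal A_N$, and let $O=(\mathbf D_t,\mathbf V_\Gamma)$. Since $P_O\ge P'_O/N$, we have $\phi_b(z)\le\phi'_b(z)+\frac{\log N}N$. On the other hand,
$$\mathbb E'[\phi_\beta(z)-\phi'_\beta(z)]=\tfrac1ND(P'_O\|P_O)\ge0.$$
It follows that $\mathbb E'|\phi_\beta(z)-\phi'_\beta(z)|\le\frac{2\log N}N$.

Thus, under the conditioned prior, $\phi'_\beta(z_j)\to x_j$ and $\phi'_\beta(0,\Gamma)\to\varphi(\Gamma)$ in $L^1$. By Lemma 2, the convergence extends to every $z$. Steps 1–4 now show that $x_j=\Phi(z_j)$ and $\varphi=\Phi(0,\cdot)$, where $\Phi$ is formed from $\varphi$. This identifies every subsequential limit law, and Lemma 2 completes the proof. ∎

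We have also shown that almost every realization of $\Phi$ arises as a function $\Psi$ in Step 1. Hence (25)–(26) apply to it. Note also that minimizers in (7) are slopes, and that limits of minimizers are minimizers.

### C. Proof of Theorem 2

The concave function $\Phi(\cdot,0)$ is almost surely differentiable at any $t$ where its mean is differentiable, which excludes only countably many $t$. At such a point, all minimizers have the same value of $J$. By (26), a limit of minimizers at $(t,\delta\mathbf I)$, as $\delta\to0$, is a minimizer lying below all others. Since $J$ is strictly increasing, $t$ is regular.

Now fix a regular $t$. As $(u,\Gamma)\to(t,0)$, the minimizers in (7) tend to $E^*$, so the difference quotients of $\Phi$ in a direction $H$ tend to $\frac12\langle H,E^*\rangle$. By (F1) and Theorem 1, every limit point of $\mathrm{mmse}(\mathbf D_u,\mathbf V_{\delta\mathbf I})$ lies between
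$$\tfrac2\delta\mathbb E[\Phi(u,2\delta\mathbf I)-\Phi(u,\delta\mathbf I)]\quad\text{and}\quad\tfrac2\delta\mathbb E[\Phi(u,\delta\mathbf I)-\Phi(u,0)].$$
Both tend to $\mathbb E\,\mathrm{tr}E^*$ as $(u,\delta)\to(t,0)$.

Apply Lemma 4 to the last $\eta N$ measurements with $\tau=\eta^2N$. Then apply (20) with $\theta=\beta K_\beta$ and $A=\mathbf V_{\eta^3\mathbf I}$. This gives
$$\mathrm{mmse}(\mathbf D_t)\le\mathrm{mmse}(\mathbf D_{t-\eta},\mathbf V_{\eta^3\mathbf I})+C\sqrt\eta+o(1).$$
Letting $\eta\to0$ shows that $\limsup\mathrm{mmse}(\mathbf D_t)\le\mathbb E\,\mathrm{tr}E^*$, so $\mathbf D_t$ is robust. Lemma 3(c) and Theorem 1 give the convergence of the error matrix.

For (10), let $a$ be a unit-norm matrix in the direction of $\hat\beta-m$, and append the sign of $\langle a,\beta-m\rangle$ to the hint. Lemma 3(a) gives $\mathbb E|\langle a,\beta-m\rangle|\to0$. The claim follows from $\|\beta-\hat\beta\|^2\ge\|\beta-m\|^2-\langle a,\beta-m\rangle^2$. ∎

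### D. Proof of Theorem 3

Write $F=F(E^*)$. We convert the measurements into Gaussian observations one block at a time, along a path on which the error matrix stays close to $E^*$. Since the prior is stable, Steps 1–4 of Section V-B apply with $\Psi=\Phi$.

*1) The path.* Consider the segment $z(u)=(u,(t-u)F)$ for $0\le u\le t$. With $E=E^*$, the objective in (7) is an affine majorant of the jointly concave function $\Phi$. It equals $\Phi$ at $z(t)$ by definition, and at $z(0)$ by (25). It therefore equals $\Phi$ on the whole segment.

Any minimizer at an interior point of the segment gives an affine majorant that touches $\Phi$ there, and hence also at $z(t)$. Thus $E^*$ is the only minimizer at $z(u)$ for $0<u\le t$.

*2) The statistic.* For fixed $p\times r$ matrices $b,m$, let $X\sim N(0,\mathbf I)$ and $Y\sim W(\cdot|b^TX)$. Call the pair *ideal* if
$$m^Tm=\mathbf I-E^*,\qquad m^T(b-m)=0,\qquad(b-m)^T(b-m)=E^*.$$
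Let $g=g(m^TX,Y)$ be as in (3) with $E=E^*$. Since $\mathbb E[g|U_0]=0$ and $\mathbb E[U_1g^T]=E^*F$, an ideal pair satisfies $\mathbb E[Xg^T]=(b-m)F$.

Fix a small $\eta>0$. Choose a bounded function $h$, Lipschitz in its first argument, within $\eta^2$ of $(1-\eta)g$ in $L^2$. For ideal pairs, $h=h(m^TX,Y)$ satisfies
$$\mathbb E[hh^T]\prec(1-\tfrac32\eta)F,\qquad\big\|\mathbb E[Xh^T]-(b-m)F\big\|<C\eta.\tag{29}$$
Both left-hand sides depend only on the Gram matrix of $(b,m)$. They depend on it continuously: represent the pair in dimension $2r$, change variables so that $b$ is fixed, and use dominated convergence. Thus (29) holds in a neighborhood of the ideal Gram matrix.

*3) The coupling.* For a large integer $M$, set $\ell=tN/M$ and $u_j=t(1-j/M)$. Block $j$ consists of the measurements with indices in $(u_jN,u_{j-1}N]$. Let $\mathbf T_0=\mathbf V_{\delta\mathbf I}$, with fresh noise.

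We construct $\mathbf T_1,\dots,\mathbf T_M$ so that $\mathbf T_j-\ell\beta F$ has i.i.d. $N(0,\ell F)$ rows and is independent of $(\beta,\mathbf T_{<j},\mathbf D_{u_j})$. Inductively, $(\mathbf T_{<j},\mathbf D_{u_j})$ is then equivalent to the usual observation at the point
$$\big(u_j,\ (t-u_j)F+\delta\mathbf I-\tfrac tMF\big).$$
Choose a positive $\delta=O(1/M)$ such that the slope is unique at each of these $M$ points, and let $m_j=\mathbb E[\beta|\mathbf T_{<j},\mathbf D_{u_j}]$. By Step 1 and compactness, these slopes are uniformly close to $E^*$ when $M$ is large and $u_j\ge\eta$. For such $j$, (27) shows that $(\beta,m_j)$ satisfies (29) with probability $1-o(1)$.

For $i$ in block $j$, set $h_i=h(m_j^TX_i,Y_i)$ and $G=\sum_ih_ih_i^T$. If $u_j<\eta$ or $G\not\preceq(1-\eta)\ell F$, reset all $h_i$ and $G$ to zero. Let $\Pi$ project onto the span of the columns of $\beta$ and $m_j$. With a fresh standard Gaussian matrix $\mathbf Z_j$, define
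$$\begin{aligned}\hat{\mathbf T}_j&:=\ell m_jF+\sum_iX_ih_i^T+\mathbf Z_j(\ell F-G)^{1/2},\\\mathbf T_j&:=(\mathbf I-\Pi)\hat{\mathbf T}_j+\ell\beta F+\Pi\mathbf Z_j(\ell F)^{1/2}.\end{aligned}\tag{30}$$
Condition on $(\beta,\mathbf T_{<j},\mathbf D_{u_j})$ and on all $(\Pi X_i,Y_i)$ in the block. The $h_i$ are then fixed, while the $(\mathbf I-\Pi)X_i$ remain independent standard Gaussian vectors in the orthogonal complement. Hence $\mathbf T_j$ has exactly the required law. We set $\mathbf V_{\Gamma^*}:=\big(\sum_{j\ge1}\mathbf T_j\big)(tNF)^{-1/2}$.

*4) The missing information.* The law of $\hat{\mathbf T}_j$ given $(\beta,\mathbf D_t,\mathbf T_{<j})$ does not involve $\beta$. Therefore, $I(\beta;\mathbf T_j|\mathbf D_t,\mathbf T_{<j})$ is at most the expected divergence between the conditional laws of $\mathbf T_j$ and $\hat{\mathbf T}_j$.

These Gaussian laws differ only on the range of $\Pi$, in at most $2r^2$ dimensions. There, the row covariances are $\ell F$ and $\ell F-G\succeq\eta\ell F$, and the means differ by
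$$\Delta_j=\Pi\sum_iX_ih_i^T-\ell(\beta-m_j)F.$$
The divergence is thus at most $C\|\Delta_j\|^2/(\eta\ell)+C/\eta$.

If $u_j\ge\eta$, then (29) and the law of large numbers show that a reset has probability $o(1)$, and that $\mathbb E\|\Delta_j\|^2\le(C\eta^2+o(1))\ell^2$. Here we use that $\Pi X_ih_i^T$ has bounded fourth moments. For each of the at most $\eta M/t+1$ other blocks, we have $G=0$, and the divergence is at most $C\ell$. Including $\mathbf T_0$, we obtain
$$I(\beta;\mathbf V_{\Gamma^*}|\mathbf D_t)\le C(\eta+1/M)N+o(N).$$
Letting $\eta\to0$ and $M\to\infty$ slowly gives the first claim in (11).

*5) Posterior means.* Both $E^*$ and $\mathsf E(0,\Gamma^*)\succeq E^*$ are slopes at $(0,\Gamma^*)$. By (24) and (22), the latter also minimizes $R+tJ$, so the two coincide. Thus $\limsup\mathrm{mmse}(\mathbf V_{\Gamma^*})\le\mathrm{tr}E^*$.

By Lemma 3(a), $\mathbb E[\beta|\mathbf D_t,\mathbf V_{\Gamma^*}]$ is within $o(1)$ of $\mathbb E[\beta|\mathbf D_t]$ in $L^2$, so its mean square error tends to $\mathrm{tr}E^*$. By orthogonality, it is also within $o(1)$ of $\mathbb E[\beta|\mathbf V_{\Gamma^*}]$. ∎

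### E. Proof of Theorem 4

Let $f=\mathbf 1_S/\sqrt k$ and $V^f=N^{1/4}f+\mathbf Z$. Note that $V^f$ is a hint for any observation. We say that $O$ is *as good as* $O'$ if, for every decoder $\hat S'(O')$, there is a possibly randomized decoder $\hat S(O)$ with $|S\setminus\hat S|\le|S\setminus\hat S'|+o_P(k)$.

**Lemma 5.** *If $\mathbb E\|\mathbb E[f|O,O',V^f]-\mathbb E[f|O]\|^2\to0$, then $O$ is as good as $O'$.*

*Proof.* For any decoder $\hat S$ based on $(O,O')$, apply (21) with $a=\mathbf 1_{\hat S}/\sqrt k$. This gives
$$|S\cap\hat S|/k=\langle a,f\rangle=\langle a,\mathbb E[f|O]\rangle+o_P(1).$$
The leading term is maximized by selecting the $k$ largest entries of $\mathbb E[f|O]$. ∎

**Lemma 6.** *Assume [A5]. Let $A$ be a hint for $O$, let $\zeta>0$, and let $\mathbf V'=\sqrt{\zeta N}\beta K_\beta+\mathbf Z$, where $K_\beta\to\mathbf I$ uniformly. Then $(O,\mathbf V')$ is as good as $(O,A)$.*

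*Proof.* Set $A'=(A,V^f)$ and $\tilde\beta=\beta K_\beta$. Since $k=O(N)$, we can generate from $\mathbf V'$ a total of $\lceil N/k\rceil$ observations $\mathbf V^l=a\sqrt k\tilde\beta+\mathbf Z^l$ with independent noises, for some constant $a>0$. By data processing,
$$\sum_lI(A';\mathbf V^l|O,\mathbf V^{<l})\le I(A';\beta|O)=o(N).$$
Hence one term is at most $\epsilon^2k$, for some positive $\epsilon\to0$. Fix this $l$.

Give the rows independent uniform marks in $[0,1]$, and let $\mathcal J_\lambda$ be the set of rows marked below $\lambda$. The chain rule, taken in the order of the marks, gives
$$\int_0^1\mathbb E\sum_{j\notin\mathcal J_\lambda}I\big(A';\mathbf V^l_j\,\big|\,O,\mathbf V^{<l},\mathbf V^l_{\mathcal J_\lambda}\big)\,d\lambda\le\epsilon^2k.$$
Averaging over $\lambda\in[0,\epsilon]$, we find a deterministic set $\mathcal J$ such that $O_0:=(O,\mathbf V^{<l},\mathbf V^l_{\mathcal J})$ satisfies
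$$\sum_{j\notin\mathcal J}I(A';\mathbf V^l_j|O_0)+\mathbb E|S\cap\mathcal J|=o(k).$$

Let $\xi$ be uniform on $[-L,L]^r$, and define the bounded function $\chi(x)=1-\mathbb E[e^{\|\xi\|^2/2}\cos\langle\xi,x\rangle]$. Its Gaussian smoothing is
$$\bar\chi(x):=\mathbb E\chi(x+Z)=1-\mathbb E\cos\langle\xi,x\rangle.$$
This lies in $[0,2]$ and vanishes at zero. As $L\to\infty$, it tends to one uniformly outside any neighborhood of zero. By [A5], the vector $f^L$ with entries $\bar\chi(a\sqrt k\tilde\beta_j)/\sqrt k$ satisfies $\lim_L\limsup_N\mathbb E\|f^L-f\|^2=0$.

For $j\notin\mathcal J$, the variables $\sqrt kf^L_j$ and $\chi(\mathbf V^l_j)$ have the same conditional mean given $(O_0,A')$. Pinsker's inequality therefore gives
$$\mathbb E\big(\mathbb E[f^L_j|O_0,A']-\mathbb E[f^L_j|O_0]\big)^2\le\tfrac2k\|\chi\|_\infty^2\,I(A';\mathbf V^l_j|O_0).$$
These terms sum to $o(1)$, and the rows in $\mathcal J$ contribute at most $4\mathbb E|S\cap\mathcal J|/k=o(1)$. Let $L\to\infty$ and apply Lemma 5. ∎

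*Achievability.* By Theorem 3, $\mathbf V_{\Gamma^*}$ is a hint for $\mathbf D_t$. By Lemma 6, $(\mathbf D_t,\mathbf V')$ is as good as $\mathbf V_{\Gamma^*}$. Lemma 4 generates $\mathbf V'$ from $\eta N$ further measurements, increasing the error probability by at most $C\sqrt{\zeta/\eta}$. Since $\zeta$ is arbitrary, (12) follows.

*Converse.* It suffices to prove (13) along a subsequence of any given subsequence. Use the coupling of Theorem 3, and write $\mathbf D=\mathbf D_t$ and $\mathbf V=\mathbf V_{\Gamma^*}$. Let $A_\tau=\sqrt\tau f+\mathbf Z$. Since $(\mathbf V,V^f)$ is a hint for $\mathbf D$, (F1) gives
$$\begin{aligned}&\frac12\int_0^{\delta N}\mathbb E\big\|\mathbb E[f|\mathbf V,\mathbf D,V^f,A_\tau]-\mathbb E[f|\mathbf V,A_\tau]\big\|^2d\tau\\&\qquad=I(\beta;A_{\delta N}|\mathbf V)-I(\beta;A_{\delta N}|\mathbf V,\mathbf D,V^f)\\&\qquad\le I(\beta;A_{\delta N}|\mathbf V)-I(\beta;A_{\delta N}|\mathbf D)+o(N).\end{aligned}\tag{31}$$

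To evaluate the last line, apply Theorem 1 to the block-diagonal signal $\beta\oplus f\in\mathbb R^{2p\times(r+1)}$, with a channel that ignores its last input. Along a subsequence, this gives functions $\phi^+$, $R^+$, and $\Phi^+$. The function $J^+$ is $J$ applied to the upper-left block. The last line of (31), divided by $N$, tends to the expectation of
$$\big[\phi^+(\Gamma^*\oplus\delta)-\phi^+(\Gamma^*\oplus0)\big]-\big[\Phi^+(t,0\oplus\delta)-\Phi^+(t,0)\big].\tag{32}$$

We claim that (32) is almost surely at most $o(\delta)$. Take any sequence $\delta\to0$ along which minimizers at $(t,0\oplus\delta)$ converge to some $E^+$. Let $E$ be the upper-left block of $E^+$, and let $x$ be its last diagonal entry. The second bracket is at least $\frac\delta2(x-o(1))$.

Since the original prior is stable, $\phi^+(\Gamma\oplus0)=\phi(\Gamma)$ and $\Phi^+(t,0)=\Phi(t,0)$. The first identity gives $R(E)\le R^+(E^+)$. As $E^+$ is a minimizer at $(t,0)$, the second then forces $E=E^*$. By (25), $E^+$ is a slope of $\phi^+$ at $\Gamma^*\oplus0$, so the first bracket is at most $\frac\delta2x$. This proves the claim.

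Since (32) is bounded by $\delta$, Fatou's lemma shows that its mean is also at most $o(\delta)$. There is therefore a sequence $\tau=o(N)$ at which the integrand in (31) tends to zero. By Lemma 5, $(\mathbf V,A_\tau)$ is as good as $\mathbf D$. Finally, $A_\tau$ is a hint for $\mathbf V$, so Lemma 6 with $K_\beta=\mathbf I$ and $\zeta=\eta$ yields (13). ∎

### F. Proof of Theorem 5

Given $\beta=b$ and an observation $O$, let $\Lambda_\Delta$ be the likelihood ratio of $b+\Delta$ to $b$. Define
$$\pi_\epsilon(O):=\Big(\sum_{\Delta:\ b+\Delta\in\mathcal T,\ \|\Delta\|\le\epsilon}\Lambda_\Delta\Big)^{-1}.$$
Then $\pi_2$ is the posterior probability of the true signal, and $\pi_2/\pi_\epsilon$ is the posterior mass of the $\epsilon$-ball around it. Consequently,
$$(1-P_{\rm e}(O))^2\le\mathbb E\pi_2\le1-P_{\rm e}(O),\qquad\mathbb E|\pi_\epsilon-\pi_2|\le2\,\mathrm{mmse}(O)/\epsilon^2.\tag{33}$$

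The following comparison is non-asymptotic.

**Lemma 7.** *For each $\eta\in(0,1)$, there is an $\epsilon>0$, independent of $n$ and $\mathcal T$, such that $\mathbf V_\pm=(1\pm\eta)\sqrt{nF_0}\,\beta+\mathbf Z$ satisfy*
$$\mathbb E\big[\pi_\epsilon(\mathbf V_-)^{1/(1-\eta)}\big]\le\mathbb E\,\pi_\epsilon(\mathbf D_t)\le\mathbb E\big[\pi_\epsilon(\mathbf V_+)^{1/(1+\eta)}\big].\tag{34}$$

*Proof.* Fix $b$. For $\mathbf D_t$, the ratio $\Lambda_\Delta$ is a product of $n$ independent copies of
$$L_\Delta=\frac{w(Y|U+\langle X,\Delta\rangle)}{w(Y|U)},\qquad U=\langle X,b\rangle.$$
We replace these factors, one at a time, by independent copies of
$$L^\pm_\Delta=\exp\big(\sqrt{F_0}\langle Z,\Delta\rangle-\tfrac12(1\pm\eta)F_0\|\Delta\|^2\big),\qquad Z\sim N(0,\mathbf I).$$
Given the other factors, the reciprocal of the sum is proportional to $1/\int L_\Delta\,d\mu$, where $\mu$ is a probability measure on the admissible $\Delta$. Write $\bar\Delta=\int\Delta\,d\mu$ and $v=\int\|\Delta\|^2d\mu$. The asymptotics below are as $\epsilon\to0$, uniformly in $b$ and $\mu$.

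By [A6], $|\log L_\Delta|/\|\Delta\|$ is uniformly sub-exponential. Together with the continuity of $g_0$, this gives
$$\big\|L_\Delta-1-g_0(U,Y)\langle X,\Delta\rangle\big\|_{L^4}=o(\|\Delta\|),\qquad\|1/L_\Delta\|_{L^4}=O(1).$$
Set $T=\int L_\Delta\,d\mu-1$, which has mean zero, and use the identity
$$\frac1{1+T}=1-T+T^2-\frac{T^3}{1+T}.$$
By the Hölder and Jensen inequalities, the last term has mean $O(v^{3/2})$. Since $\mathcal T$ lies on the sphere, we have $\langle b,\bar\Delta\rangle=-v/2$. The component of $X$ orthogonal to $b$ is independent of $(U,Y)$, so $\mathbb ET^2=F_0\|\bar\Delta\|^2+o(v)$. Thus
$$\mathbb E\frac1{\int L_\Delta\,d\mu}=1+F_0\|\bar\Delta\|^2+o(v).$$
The same calculation, with $\mathbb EL^\pm_\Delta=e^{\mp\eta F_0\|\Delta\|^2/2}$, gives
$$\mathbb E\frac1{\int L^\pm_\Delta\,d\mu}=1+F_0\|\bar\Delta\|^2\pm\tfrac12\eta F_0v+o(v).$$
For small $\epsilon$, each replacement by $L^+$ can therefore only increase the expectation, and each replacement by $L^-$ can only decrease it.

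A product of $n$ factors $L^\pm_\Delta$ is the likelihood ratio for $\mathbf V_\pm$ raised to the power $1/(1\pm\eta)$. We obtain (34) because $\sum x_i^a\le(\sum x_i)^a$ for $a\ge1$, with the reverse inequality for $a\le1$. ∎

If $t<t_0$, choose a regular $t'\in(t,t_0)$. Then $e^*(t')>0$, and Theorem 2 gives $P_{\rm e}(\mathbf D_t)\to1$.

Now let $t>t_0$. Then zero is the unique minimizer of $R+tJ$, so $\mathrm{mmse}(\mathbf D_t)\to0$. If also $tF_0>\gamma_0$, then $P_{\rm e}(\mathbf V_-)\to0$ for small $\eta$, and (33)–(34) give $P_{\rm e}(\mathbf D_t)\to0$.

It remains to treat $t_0<t<\gamma_0/F_0$, since the endpoint $t=t_0$ then follows by monotonicity. The Gaussian logarithmic Sobolev inequality, applied to $u\mapsto w(y|U_0+u)$ and averaged over $y$ and $U_0$, gives
$$J(e)\le F_0e/2.\tag{35}$$
Hence, for $\gamma\ge tF_0$,
$$R(0)\ge\phi(\gamma)=\min_e\{R(e)+\gamma e/2\}\ge\min_e\{R(e)+tJ(e)\}=R(0).$$
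The profile is constant in this range, so $\mathrm{mmse}(\mathbf V_+)\to0$ by (F1). By (33)–(34), $P_{\rm e}(\mathbf D_t)\to0$ would imply $P_{\rm e}(\mathbf V_+)\to0$, which is false for small $\eta$. Likewise, $P_{\rm e}(\mathbf V_+)\to1$ implies $P_{\rm e}(\mathbf D_t)\to1$. ∎

## VI. Conclusion

For Gaussian measurement matrices, the limits of support recovery separate into two parts. The channel enters through $J$ and its derivative, and the prior enters through the denoising problem. This holds whatever the structure of the support and whatever the ambient dimension.

Our results leave several cases open. They do not cover sparse measurement matrices, such as those of group testing. Theorem 5 requires $r=1$ and a uniform prior on a finite set, and Theorems 3 and 4 do not treat an error matrix that is singular but non-zero. Finally, our decoders compute posterior means, and we make no claim that they are efficient.

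## Appendix A: Proofs of Auxiliary Results

### A. Proof of Lemma 1

*Part (iii), and the continuity of $J$.* Let $\nu$ be the input law in [A3], let $Q$ be the corresponding output law, and let $w(y|u)$ be the density of $W$ with respect to $Q$. Then $w\log w\in L^1(\nu\times Q)$. For large $N$, the law of $b^TX$ is at most $C\nu$. Define
$$\bar w=\int w(y|b^TX)\,\mu(db),\qquad w_E=\mathbb E[w(y|U_0+U_1)\,|\,U_0,y],$$
regarded as random variables with $y\sim Q$ independent of everything else.

By Jensen's inequality, $\mathbb E\chi(\bar w)\le C\int\chi(w)\,d(\nu\times Q)$ for every convex $\chi\ge0$, and the same holds for $w_E$. Taking $\chi(x)=x(\log x-L)^+$ with $L\to\infty$ shows that $\bar w\log\bar w$ and $w_E\log w_E$ are uniformly integrable. Also, $x|\log x|\le Le^{-L}$ when $L\ge1$ and $x\le e^{-L}$. Hence the information density $\log w-\log\bar w$ is uniformly integrable under the true law.

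The mutual information of one measurement is $\mathbb E[w\log w]-\mathbb E[\bar w\log\bar w]$, and $J(E)$ has the same form with $w_E$. The first terms agree in the limit by dominated convergence. It remains to show that $\bar w\to w_E$ in distribution, and that the law of $w_E$ is continuous in $E$.

The maps $w\mapsto\bar w$ and $w\mapsto w_E$ are uniformly bounded on $L^1$. We may therefore replace $w$ by a bounded function that is uniformly Lipschitz in $u$. Continuity in $E$ is then immediate.

For independent $b,b'\sim\mu$, the covariance condition gives $m^T(b-m)\to0$ and $(b-m)^T(b'-m)\to0$ in probability. The Gaussian vector $(m^TX,(b-m)^TX,(b'-m)^TX)$ thus has limiting covariance $(\mathbf I-E)\oplus E\oplus E$. Expanding the square shows that $\bar w-\mathbb E_{U_1}w(y|m^TX+U_1)\to0$ in $L^2$, as required.

*Part (i).* Write the input as $U_0+U_H+U_1$, with independent terms of covariances $\mathbf I-E-H$, $H$, and $E$. The chain rule gives
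$$J(E+H)-J(E)=I(U_H;Y|U_0)\ge0.$$
Increasing $E$ removes from the conditioning a summand that is independent of $U_H$, which cannot increase this quantity. Thus these increments are non-increasing in $E$.

Both properties are inherited by $J_\epsilon(E):=\mathbb EJ(\epsilon\mathbf I+(1-2\epsilon)E+\Xi)$, where the symmetric matrix $\Xi$ has a smooth density supported on $\|\Xi\|_{\rm op}\le\epsilon/2$. By continuity, $J_\epsilon\to J$ uniformly.

*Part (ii).* Let $U=U_0+U_1$. Observing $U_0$ is equivalent to observing $\Lambda^{1/2}U+Z$ with $\Lambda=E^{-1}-\mathbf I$, and
$$J(E)=I(U;Y)+I(U;U_0|Y)-I(U;U_0).$$
By (F1), the gradient in $\Lambda$ is $\frac12\big(\mathbb E\,\mathrm{Cov}(U|U_0,Y)-E\big)=-\frac12EF(E)E$. Since $d\Lambda=-E^{-1}(dE)E^{-1}$, the gradient in $E$ is $\frac12F(E)$. It is non-increasing by the proof of part (i). ∎

### B. Proof of Lemma 2

Adding a measurement changes the information density by a one-measurement information density under the current posterior. These changes are uniformly integrable by Lemma 1(iii). Together with (F2), this shows that $i_N(z)$ is uniformly integrable.

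Let $\Delta_i$ be the change in $Ni_N(z)$ when measurement $i$ is added to all the other observations. Let $\mathcal F_i$ be generated by $\beta$, the noise $\mathbf Z$ in $\mathbf V_\Gamma$, and the first $i$ measurements. By conditional independence, the Doob martingale of $Ni_N(z)$ has increments $\mathbb E[\Delta_i|\mathcal F_i]-\mathbb E[\Delta_i|\mathcal F_{i-1}]$. Truncating $\Delta_i$ at level $L$ bounds the $L^1$ norm of their sum by
$$2L\sqrt n+2n\max_i\mathbb E\big[|\Delta_i|\mathbf 1\{|\Delta_i|>L\}\big].$$
This is $o(N)$ when $L=N^{1/4}$. Moreover, $N\mathbb E[i_N(z)|\mathcal F_0]$ is $O(\sqrt N)$-Lipschitz in $\mathbf Z$, so its variance given $\beta$ is $O(N)$ by the Gaussian Poincaré inequality. This proves the concentration claim.

By data processing, $\phi_b(z)$ is non-decreasing in $z$. By (F1) and Lemma 1(iii), its mean is Lipschitz up to an error $C/N$. Comparing $z$ and $z'$ with a common upper bound gives the stated $L^1$ estimate. Finally, (F2) gives $0\le\phi_b(\Gamma+H)-\phi_b(\Gamma)\le C\,\mathrm{tr}H$ for $H\succeq0$, and the same comparison shows that the profiles are Lipschitz. ∎

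## Appendix B: Proof of Proposition 1

Let $\tau=N\gamma$ and $\mathbf V=\mathbf V_\gamma$, and let $L$ be the density of $\mathbf V$ with respect to the standard Gaussian law. Then
$$\imath(\beta;\mathbf V)=\tfrac\tau2\|\beta\|^2-\log L(\mathbf V)+o_P(N).$$
Since $\|\mathbf Z_S\|^2=o_P(N)$, we have $\|\mathbf V_s\|^2=\tau\|\beta_s\|^2+o_P(N)$ uniformly in $s\subseteq S$. It thus suffices to show that $\log L(\mathbf V)=M+o_P(N)$, where
$$M:=\max_{s\subseteq S}\big\{\tfrac12\|\mathbf V_s\|^2-c(s)\big\}.$$

For the upper bound, group the candidate signals by the intersection $s$ of their support with $S$. The coordinates outside $S$ contribute a likelihood ratio of mean one, and those in $s$ contribute at most $e^{\|\mathbf V_s\|^2/2}$. Hence $\mathbb E[L(\mathbf V)|\beta,\mathbf V_S]\le2^ke^M$, and Markov's inequality applies.

For the lower bound, let $L_s$ be the density obtained by raising the variance to $1+\tau/k$ on $s$. Since $\sum_se^{-c(s)}=2^k$, the function $L'=2^{-k}\sum_se^{-c(s)}L_s$ is a probability density. Thus $\mathbb E[L'(\mathbf V)/L(\mathbf V)]\le1$, and so $\log L(\mathbf V)\ge\log L'(\mathbf V)-o_P(N)$. Finally,
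$$\log L_s(\mathbf V)=\frac\tau{\tau+k}\cdot\frac{\|\mathbf V_s\|^2}2-\frac{|s|}2\log\Big(1+\frac\tau k\Big)=\frac{\|\mathbf V_s\|^2}2-o_P(N)$$
uniformly in $s\subseteq S$, so $\log L'(\mathbf V)\ge M-o_P(N)$. ∎
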